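\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Function theory of shrinking K\"ahler-Ricci solitons]{On the function theory of gradient shrinking K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two-sided volume estimates and the Neumann Poincar\'e inequality, for balls of every center and radius, on any complete noncompact gradient shrinking K\"ahler-Ricci soliton. No assumption is made on the curvature. It follows that positive harmonic functions are constant, which answers a question of Munteanu and Sesum in the K\"ahler case. We also bound, with the sharp order, the dimension of the space of harmonic functions of polynomial growth. Gaussian bounds for the heat kernel and an isoperimetric inequality are further consequences.
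\end{abstract}

\maketitle

\section{Introduction and the results}

A gradient shrinking Ricci soliton is a complete connected Riemannian manifold $(M,g)$ carrying a function $f$ with
\[
Ric+Hess(f)=\tfrac12 g .
\]
Such manifolds model the singularities of the Ricci flow. We normalize $f$ by $R+|\nabla f|^2=f$, where $R$ is the scalar curvature. In this paper $g$ is K\"ahler, of complex dimension $m$, and $\mu=\log\int_M(4\pi)^{-m}e^{-f}$ denotes the entropy.

On a complete manifold with nonnegative Ricci curvature, positive harmonic functions are constant \cite{Y}. The heat kernel has two-sided Gaussian bounds \cite{LY}, and the harmonic functions of a given polynomial growth form a finite dimensional space \cite{CM,L}. Munteanu and Sesum \cite[Section 3]{MS} asked whether the first of these theorems holds on shrinking solitons. In the K\"ahler case they proved it for harmonic functions of finite energy, in place of positive ones. The difficulty is that the Ricci curvature may change sign, as it does in the examples of \cite{FIK}. The soliton equation controls the Bochner formula for $\Delta-\nabla f\cdot\nabla$, whereas the question concerns $\Delta$.

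Later results have required extra hypotheses on the function or on the soliton. Holomorphic functions were treated by Munteanu and Wang \cite{MW}. The finite energy theorem was extended to gradients in other $L^p$ spaces by Luo \cite{Lu}, who restated the question, and to $L^2$ harmonic one-forms by He, Wu and Zhang \cite{HWZ}. Wu and Wu \cite{WW} obtained finite dimensionality when $R$ decays quadratically. Mai and Ou \cite{MO} obtained it, together with the Liouville theorem for bounded functions, when $R$ is constant.

Meanwhile much has been learned about K\"ahler solitons. Sun and Zhang \cite{SZ} proved that there is a proper surjective holomorphic map
\[
\pi:M\to Y
\]
with connected fibers onto a normal affine variety $Y$. We write $k=\dim_{\mathbb C}Y$, so that $k\ge1$ when $M$ is noncompact. Li and Zhang showed that the volume growth about a fixed point has order $2k$ \cite{LZ1}. They also showed that $R$ is bounded \cite{LZ2}, following the Type I estimate of Jian and Song \cite{JS1} for compact flows.

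Our first result answers the question for K\"ahler solitons. Let $\mathcal H_\alpha$ be the space of harmonic functions which are $O(r^\alpha)$, where $r$ is the distance to a fixed point.

\begin{thm}\label{thm-har}
On a complete noncompact gradient shrinking K\"ahler-Ricci soliton, every positive harmonic function is constant. Moreover,
\[
\dim\mathcal H_\alpha\le C\alpha^{2k-1}\quad\text{for all }\alpha\ge1 .
\]
\end{thm}

The exponent is attained by $\mathbb C^k\times N$ with $N$ a compact soliton. Here and below, constants depend only on $m$ and a lower bound for $\mu$. By the entropy estimate of Zhang \cite{Z}, which we do not otherwise use, they can be taken to depend on $m$ alone.

Theorem \ref{thm-har} follows from our main result. This is the analogue of the volume comparison theorem and of Buser's inequality \cite{Bu}. Put
\[
V(r)=\min\{r^{2m},r^{2k}\}.
\]

\begin{thm}\label{thm-main}
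Let $(M,g)$ be a complete noncompact gradient shrinking K\"ahler-Ricci soliton. For every ball $B=B(x,r)$,
\[
C^{-1}V(r)\le\Vol(B)\le C\,V(r).
\]
For $p=1,2$ and every smooth function $h$, with mean value $h_B$ on $B$,
\[
\int_B|h-h_B|^p\le Cr^p\int_B|\nabla h|^p .
\]
\end{thm}

\begin{cor}\label{cor-heat}
On such a soliton the heat kernel $H_0$ of $\Delta$ satisfies, for all $x,y\in M$ and $t>0$,
\[
\frac{C^{-1}}{V(\sqrt t)}\,e^{-Cd^2(x,y)/t}\le H_0(x,y,t)\le\frac{C}{V(\sqrt t)}\,e^{-d^2(x,y)/Ct}.
\]
The soliton is nonparabolic if and only if $k\ge2$. Every bounded smooth domain $\Omega$ satisfies
\[
Area(\partial\Omega)\ge C^{-1}\min\big\{\Vol(\Omega)^{1-\frac1{2m}},\Vol(\Omega)^{1-\frac1{2k}}\big\}.
\]
\end{cor}

The K\"ahler condition is essential to our proof. We do not settle the question of \cite{MS} for Riemannian solitons.

The main problem lies at large scales, where the soliton may be collapsed and its Ricci curvature gives no useful control. A ball of radius $r\gg1$ is noncollapsed at time $-r^2$ of the associated Ricci flow, and a Poincar\'e inequality is available at that time. Comparing the two metrics directly would lose a power of $r$. Instead we average the function over the fibers of $\pi$ and measure its gradient with a Bergman form. This form is pulled back from $Y$ and is dominated by the metric at all later times. The set where it degenerates has small capacity, so the inequality can be transferred without loss.

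Several ingredients have their origin elsewhere. The heat kernel methods are those of Hein and Naber \cite{HN} and Bamler \cite{Ba}, in the form given for solitons by Li and Wang \cite{LW1,LW2}. Correcting $d^c$ of a function by exact forms is reminiscent of Chiu's work \cite{Chi} on Calabi-Yau manifolds. The construction of peak functions follows the scheme of Tian and of Donaldson and Sun \cite{DS}. Sobolev inequalities for degenerating compact K\"ahler metrics were proved, by a different method, in \cite{GPSS}. Along the way we recover the scalar curvature bound of \cite{LZ2}, in terms of $m$ and $\mu$, and a bound for the diameter of the fibers, which for compact flows is due to \cite{JS2}. We claim no novelty for these two statements.

The paper is arranged as follows. Section \ref{sec-heat} collects facts about the heat equation. In Section \ref{sec-pot} we prove an integral estimate for the potential, and in Section \ref{sec-hol} we use it to construct holomorphic functions. Theorem \ref{thm-main} is proved in Section \ref{sec-vol}. Theorem \ref{thm-har} and Corollary \ref{cor-heat} are proved in Section \ref{sec-har}.

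\section{The heat equation on shrinking solitons}\label{sec-heat}

We may assume $m\ge2$, since the only noncompact example with $m=1$ is the flat plane. Recall that $R\ge0$ \cite{Ch}, and that $2\sqrt f$ differs from the distance to a fixed point by a bounded amount \cite{CZ}. Any further dependence of a constant is shown by a subscript.

For $t<0$ let $\psi_t$ be the biholomorphisms generated by $\nabla f/|t|$, with $\psi_{-1}=id$. Then $g_t=|t|\psi_t^*g$ solves $\partial_tg=-2Ric$. Objects without a time index refer to $g=g_{-1}$ unless another time is understood. Put
\[
u=|t|\,f\circ\psi_t,\qquad\Box=\partial_t-\Delta,\qquad d^c=i(\bar\partial-\partial).
\]
If $\omega_t$ is the K\"ahler form and $\rho_t$ the Ricci form, the soliton identities become
\begin{equation}\label{id}
\partial_tu=-|t|R,\quad\Box u=-m,\quad|\nabla u|^2+t^2R=u,\quad dd^cu=\omega_t-2|t|\rho_t .
\end{equation}
A parabolic rescaling of $(g_t,u)$ is its pull-back by a biholomorphism. So an estimate proved at time $-1$ holds, suitably scaled, at every time.

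We use cut-off functions $\chi=\eta(u/j)$, where $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. We write $\chi\to1$ for $j\to\infty$. By (\ref{id}), $|\nabla\chi|^2+|\Box\chi|\le C/j$, and at a fixed time $\Delta\chi$ is bounded independently of $j$.

The flow has a positive heat kernel $H(x,t;y,s)$, and $d\nu_{x,t;s}=H(x,t;\cdot,s)\,dV_s$ is a probability measure \cite{LW1}. Let $P_{t,s}h(x)=\int h\,d\nu_{x,t;s}$. Up to the maps $\psi_t$, this is the semigroup of $\Delta-\nabla f\cdot\nabla$ at time $\log(s/t)$. The Bakry-\'Emery theory \cite[Chapters 3--5]{BGL} therefore gives, for $P=P_{t,s}$ and $\tau=t-s$,
\begin{gather}
|\nabla Ph|\le P|\nabla h|,\qquad2\tau|\nabla Ph|^2\le P(h^2)-(Ph)^2\le2\tau P|\nabla h|^2,\label{grad}\\
(Ph)^2(y)\le e^{d_t^2(x,y)/2\tau}P(h^2)(x).\label{harn}
\end{gather}

When a pole $(x_0,t_0)$ has been fixed, we put $\tau=t_0-t$ and
\[
\nu_\tau=\nu_{x_0,t_0;t}=(4\pi\tau)^{-m}e^{-\phi}dV_t,\qquad E=Ric+Hess(\phi)-\frac{g_t}{2\tau}.
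\]
The norm of $L^p(\nu_\tau)$ is written $\|\cdot\|_{p,\tau}$ or $\|\cdot\|_p$. The same theory gives the logarithmic Sobolev inequality of \cite{HN} for $\nu_\tau$. By Gross's argument it implies hypercontractivity (see \cite[Section 12]{Ba}): for $1<q\le p$,
\begin{equation}\label{hyp}
\|P_{t_0-\tau',t_0-\tau}h\|_{p,\tau'}\le\|h\|_{q,\tau}\quad\text{if }(p-1)\tau'\le(q-1)\tau .
\end{equation}

\begin{lem}\label{lem-duh}
Let $w$ be smooth on $M\times[t_0-\tau,t_0]$ and bounded by a polynomial in $u$. Suppose that $\Box w$ is bounded on one side by a function integrable against $d\nu_{\tau'}d\tau'$. Then
\[
w(x_0,t_0)=\int w\,d\nu_\tau+\int_0^\tau\!\!\int\Box w\,d\nu_{\tau'}d\tau' .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-duh}]
Apply Dynkin's formula to the diffusion with laws $\nu_{\tau'}$, stopped when it leaves $\{u<j\}$. By (\ref{id}), $|\Box(1+u)^N|\le C_N(1+u)^N$. Hence $u$ has finite moments, and the probability of leaving before time $\tau$ is $O(j^{-N})$ for every $N$. Now let $j\to\infty$, using monotone and dominated convergence.
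\end{proof}

\begin{lem}\label{lem-int}
For every pole,
\begin{equation}\label{ints}
\int R\,d\nu_\tau\le\frac m\tau,\qquad\int_\tau^\infty\|Ric\|_2^2\,d\tau'\le\frac m{2\tau},\qquad\int_0^\infty2\tau\|E\|_2^2\,d\tau\le|\mu| .
\end{equation}
If $q\in W^{1,1}$ has compact support and $0\le q\le1$, then
\begin{equation}\label{var}
\Var_{\nu_\tau}(q)\le3\sqrt\tau\,\|\nabla q\|_{1,\tau}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-int}]
Since $\Box R=2|Ric|^2$, the function $a(\tau)=\int R\,d\nu_\tau\ge0$ satisfies $-a'=2\|Ric\|_2^2\ge a^2/m$. This gives the first two estimates.

Perelman's quantity $W=\tau(2\Delta\phi-|\nabla\phi|^2+R)+\phi-2m$ is nonpositive \cite[Section 8]{LW1}. The logarithmic Sobolev inequality of \cite[Theorem 1]{LW1} holds with constant $\mu$ at all scales. Applying it to $\chi H^{1/2}$ and letting $\chi\to1$, we get $\int W\,d\nu_\tau\ge\mu$. Perelman's identity \cite[Section 9]{P} gives
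\[
\frac d{dt}\int\chi W\,d\nu=2\tau\int\chi|E|^2d\nu+\int W\,\Box\chi\,d\nu .
\]
Integrating in time and letting $\chi\to1$ proves the third estimate.

For (\ref{var}) we may take $q$ smooth. Let $s=t_0-\tau$ and $q_t=P_{t,s}q$. Then $\Var(q)=2\int_s^{t_0}\int|\nabla q_t|^2d\nu\,dt$. By (\ref{grad}), $|\nabla q_t|\le(2(t-s))^{-1/2}$ and $\int|\nabla q_t|\,d\nu\le\|\nabla q\|_{1,\tau}$. Integrating in $t$ gives (\ref{var}).
\end{proof}

\section{Integral estimates for the potential function}\label{sec-pot}

Far out on the soliton $|\nabla u|$ is large. We show that $d^cu$ is nevertheless close to an exact form. Fix a pole and define
\[
N(\tau)=\inf_{v\in C_c^\infty(M)}\|d^cu-dv\|_{2,\tau}.
\]

\begin{thm}\label{thm-gauge}
For every pole $(x_0,t_0)$ and every $\tau\ge|t_0|$ we have $N(\tau)^2\le C\tau$.
\end{thm}

We begin with an estimate at a single time. Two-forms are normed so that $|\omega|^2=m$. Then $|d\gamma|^2\le2|\nabla\gamma|^2$ for any one-form $\gamma$.

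\begin{lem}\label{lem-ell}
Suppose that $E,Ric\in L^2(\nu_\tau)$. Then $\|\nabla\phi\|_4^2\le C\|Hess(\phi)\|_2$. Let $\beta$ be a smooth one-form with $\beta,d\beta\in L^2(\nu_\tau)$, and let $\gamma$ be its component orthogonal to $dC_c^\infty(M)$. Then $\gamma=\beta-dv$ for a smooth function $v$, and
\[
\|\gamma\|_1\le2\tau\|E\|_2\|\gamma\|_2+2\sqrt\tau\,\|d\beta\|_2 .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-ell}]
The first claim follows from Young's inequality and
\[
\int\chi^4|\nabla\phi|^4d\nu=\int div\big(\chi^4|\nabla\phi|^2\nabla\phi\big)\,d\nu .
\]

The form $\beta-\gamma$ is an $L^2$ limit of exact forms, so it equals $dv$ with $v\in W^{1,2}_{loc}$. Since $\gamma$ is coclosed with respect to $\nu$, the function $v$ is smooth. For compactly supported $X$ the weighted Bochner formula reads
\[
\int\langle d\gamma,dX\rangle\,d\nu=\int\Big(\langle\nabla\gamma,\nabla X\rangle+\frac1{2\tau}\langle\gamma,X\rangle+E(\gamma,X)\Big)d\nu .
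\]
Take $X=\chi Z$, where $Z=\gamma/w$ and $w=(|\gamma|^2+\varepsilon^2)^{1/2}$. The derivative of the map $\gamma\mapsto Z$ is symmetric, with eigenvalues in $[0,1/w]$. Hence $w|\nabla Z|^2\le\langle\nabla\gamma,\nabla Z\rangle$, and
\[
\langle d\gamma,dZ\rangle\le\sqrt2\,|d\gamma||\nabla Z|\le\langle\nabla\gamma,\nabla Z\rangle+\frac{|d\beta|^2}{2\varepsilon}.
\]
The terms containing derivatives of $\chi$ are
\[
\int\langle d\beta,d\chi\wedge Z\rangle\,d\nu\quad\text{and}\quad\int\langle\nabla\chi,\nabla w\rangle\,d\nu=-\int w\,(\Delta\chi-\langle\nabla\phi,\nabla\chi\rangle)\,d\nu .
\]
Both tend to zero as $\chi\to1$, because $d\beta$, $w$ and $\nabla\phi$ lie in $L^2(\nu)$. Since $|Z|\le1$ and $\langle\gamma,Z\rangle\ge|\gamma|-\varepsilon$, we obtain
\[
\|\gamma\|_1\le\varepsilon+2\tau\|E\|_2\|\gamma\|_2+\frac\tau\varepsilon\|d\beta\|_2^2 .
\]
It remains to optimize in $\varepsilon$.
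\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gauge}]
The Hodge Laplacian commutes with $d$ and $d^c$, so $\beta=d^cu$ solves the Hodge heat equation. By (\ref{id}),
\begin{equation}\label{dbeta}
|\beta|^2\le u,\qquad|d\beta|^2=m-2|t|R+2t^2|Ric|^2 .
\end{equation}
Extend a function $v\in C_c^\infty(M)$, given at time $s$, by the heat flow. The extension is bounded and has bounded gradient, so $dv$ remains in the $L^2(\nu)$ closure of $dC_c^\infty(M)$. The form $\beta-dv$ solves the Hodge heat equation. Along the Ricci flow this gives
\begin{equation}\label{boch}
\Box|\beta-dv|^2=-2|\nabla(\beta-dv)|^2,\qquad|\beta-dv|_{g_t}\le P_{t,s}|\beta-dv|_{g_s}.
\end{equation}
The second statement follows from the first by Kato's inequality and Lemma \ref{lem-duh}. In particular $N$ is nondecreasing.

Let $\gamma$ be the projection of $\beta$ at the parameter $\tau$, as in Lemma \ref{lem-ell}. Thus $\|\gamma\|_2=N(\tau)$. By (\ref{boch}), (\ref{hyp}) and H\"older's inequality,
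\begin{equation}\label{key}
N(\tau/3)^2\le\|\gamma\|_{4/3}^2\le\|\gamma\|_1\|\gamma\|_2\le2\tau\|E\|_2N(\tau)^2+2\sqrt\tau\,\|d\beta\|_2N(\tau).
\end{equation}

Put $\tau_j=9^j|t_0|$ and $y_j=N(\tau_j)^2/\tau_j$. For $j\ge1$ let $e_j=\int_{\tau_{j-1}}^{\tau_j}2\tau\|E\|_2^2\,d\tau$, so that $\sum e_j\le|\mu|$. By (\ref{ints}) and (\ref{dbeta}), some $\tau\in[\tau_j/3,\tau_j]$ satisfies both $\|d\beta\|_2\le C$ and $\tau\|E\|_2\le C\sqrt{e_j}$. Using (\ref{key}) at this $\tau$, and the monotonicity of $N$, we find
\[
y_{j-1}\le C\sqrt{e_j}\,y_j+C\sqrt{y_j}\le\tfrac12(1+Ce_j)\,y_j+C .
\]
The sequence $y_j$ is bounded, because $N(\tau)^2\le\int u\,d\nu_\tau=u(x_0,t_0)+m\tau$. Iterating from $j=\infty$ gives $y_j\le Ce^{C|\mu|}$ for all $j\ge0$. The Theorem follows by monotonicity.
\end{proof}

\begin{cor}[cf. \cite{LZ2}]\label{cor-R}
We have $|t|R\le\Lambda$, for a constant $\Lambda$ depending only on $m$ and a lower bound for $\mu$.
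\end{cor}

\begin{proof}[Proof of Corollary \ref{cor-R}]
By (\ref{dbeta}) and (\ref{boch}), $\Box(t^2R+|\beta-dv|^2)\le-m$. Lemma \ref{lem-duh} with $\tau=|t_0|$ and (\ref{ints}) give $t_0^2R(x_0,t_0)\le4m|t_0|+N(|t_0|)^2$.
\end{proof}

The following consequences are proved as in \cite{BZ}.

\begin{lem}\label{lem-geo}
Let $s<t<0$, $\tau=t-s$ and $A\ge1$.
\begin{enumerate}
\item[(i)] $dV_t\le dV_s\le(s/t)^\Lambda dV_t$ and $0\le u_s-u_t\le\Lambda\tau$.
\item[(ii)] $\Vol_tB_t(x,r)\le Cr^{2m}$ for all $r$, and $\Vol_tB_t(x,r)\ge cr^{2m}$ if $r^2\le|t|$.
\item[(iii)] $d_s\le d_t+C\sqrt\tau$. If $\tau\le r^2\le|t|$, then $B_s(x,Ar)\subset B_t(x,C_Ar)$.
\item[(iv)] $H(x,t;y,s)\le C\tau^{-m}e^{-d_s^2(x,y)/C\tau}$. If $d_s(x,y)\le A\sqrt\tau$, then $H(x,t;y,s)\ge c_A\tau^{-m}$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-geo}]
Part (i) follows by integrating in time. Part (ii) is \cite[Theorem 1.2]{LW2}, since the Nash entropy lies in $[\mu,0]$.

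By \cite[Theorem 1.3(ii)]{LW2} there is a point $z$ such that
\[
H(x,t;y,s)\le C\tau^{-m}e^{-d_s^2(z,y)/5\tau}\quad\text{for all }y .
\]
Perelman's lower bound by the reduced distance \cite[Section 7]{LW1}, applied to the constant curve, gives $H(x,t;x,s)\ge(4\pi\tau)^{-m}e^{-\Lambda}$. Hence $d_s(x,z)\le C\sqrt\tau$, and the upper bound in (iv) follows.

For $h=d_s(y,\cdot)$ we now have $|P_{t,s}h-h|\le C\sqrt\tau$, while $P_{t,s}h$ is $1$-Lipschitz for $g_t$. This is the first claim in (iii). For the second, choose a maximal family of disjoint balls $B_t(z_i,r)$ with centers in $B_s(x,Ar)$. They lie in $B_s(x,(A+C)r)$, so by (i) and (ii) there are at most $C_A$ of them. The doubled balls cover the connected set $B_s(x,Ar)$, which proves the claim.

Finally let $d_s(x,y)\le A\sqrt\tau$ and $s_1=s+\tau/2$. At least half of the mass of $\nu_{x,t;s_1}$ lies in $B_{s_1}(x,C\sqrt\tau)$. For $z$ in this ball, $d_{s_1}(y,z)\le C_A\sqrt\tau$ by (iii). Apply (\ref{harn}) to $H(\cdot,s+\tau/4;y,s)\le C\tau^{-m}$. It gives
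\[
c\tau^{-2m}\le H(y,s_1;y,s)^2\le C_A\tau^{-m}H(z,s_1;y,s).
\]
Integrating in $z$ against $\nu_{x,t;s_1}$ completes the proof.
\end{proof}

\section{Holomorphic functions on shrinking solitons}\label{sec-hol}

Let $\|F\|^2=\int|F|^2e^{-f}dV$. Choose an orthonormal basis $F_0,F_1,\dots$ of the holomorphic functions of finite norm, and put
\[
K=\sum_a|F_a|^2,\qquad\text{so that}\qquad K(x)=\sup_{F}\frac{|F(x)|^2}{\|F\|^2}.
\]
The series converges smoothly on compact sets.

\begin{thm}\label{thm-berg}
We have $C^{-1}\le Ke^{-f}\le C$ on $M$.
\end{thm}

If $F$ is holomorphic, then $w=|F|^2e^{-f}$ satisfies $\Delta w\ge-mw$. Since $R$ is bounded, the Sobolev inequality of \cite[Theorem 1]{LW1} and Moser iteration give
\begin{equation}\label{mv}
|F|^2e^{-f}(x)\le C\int_{B(x,1)}|F|^2e^{-f}.
\end{equation}
This is the upper bound in the Theorem. Also $\rho+i\partial\bar\partial f=\omega/2$. By H\"ormander's estimate on complete K\"ahler manifolds \cite[Chapter VIII]{D}, for any function $G$ with $\|G\|+\|\bar\partial G\|<\infty$ there is a holomorphic $F$ with
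\begin{equation}\label{hor}
\|F-G\|\le C\|\bar\partial G\| .
\end{equation}

The next lemma replaces the usual gradient estimate for $F$, which would require a bound for the Ricci curvature.

\begin{lem}\label{lem-cont}
If $F$ is holomorphic and $|F|e^{-f/2}\le1$, then for $x\in M$ and $0<\tau\le1$,
\[
\int|F|e^{-f/2}\,d\nu_{x,-1;-1-\tau}\le C\big(|F|e^{-f/2}(x)+\tau^{1/4}\big).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-cont}]
Take $(x,-1)$ as the pole. By Theorem \ref{thm-gauge} and (\ref{boch}), there is a solution $v$ of the heat equation on $[-2,-1]$ such that $\gamma=d^cu-dv$ satisfies $\|\gamma\|_{2,\tau}\le C$ for $\tau\le1$. Put
\[
\Psi=u+mt+iv,\qquad\sigma=Fe^{-\Psi/2}.
\]
Then $\Box\Psi=0$ and $i\bar\partial\Psi=\gamma^{0,1}$. By Lemma \ref{lem-geo}(i), $|\sigma|$ is comparable to $|F|e^{-f/2}$, and so is bounded. With the metric extended complex bilinearly,
\[
\Box\sigma=e^{-\Psi/2}\big\langle\partial F-\tfrac12F\partial\Psi,\bar\partial\Psi\big\rangle=\langle\partial\sigma,\bar\partial\Psi\rangle .
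\]
Hence $|\Box\sigma|\le|\gamma||\nabla\sigma|$. For $\sigma_0=\sigma(x,-1)$ we deduce
\[
\Box|\sigma-\sigma_0|^2\le-|\nabla\sigma|^2+C|\gamma|^2 .
\]

By Lemma \ref{lem-duh}, the bounded function $a(\tau)=\|\sigma-\sigma_0\|_{2,\tau}^2$ satisfies $a'\ge\|\nabla\sigma\|_2^2-C$. In particular $\int_0^1\|\nabla\sigma\|_2^2\,d\tau\le C$. Lemma \ref{lem-duh} applied to $\sigma$ then gives $|\int\sigma\,d\nu_\tau-\sigma_0|\le C\sqrt\tau$. Together with (\ref{grad}), this yields $a\le2\tau\|\nabla\sigma\|_2^2+C\tau$. Therefore $a'\ge a/2\tau-C$. Integrating $(a/\sqrt\tau)'\ge-C/\sqrt\tau$ from $\tau$ to $1$, we get $a(\tau)\le C\sqrt\tau$, and the Lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-berg}]
Fix $x$ and a small $\varepsilon>0$. Call a time $t$ good for the pole $(x,t_0)$ if, at that time,
\[
|t_0|\le\varepsilon|t|,\qquad t^2\|E\|_2^2\le\varepsilon^2,\qquad t^2\|Ric\|_2^2\le15m .
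\]
We claim that, if $\varepsilon$ is small enough, then for a good time $t$ there is a holomorphic function $F$ such that $w=|F|^2e^{-u_t/|t|}$ satisfies
\begin{equation}\label{peak}
w(x)\ge c,\qquad w\le C,\qquad\int w\,dV_t\le C|t|^m .
\end{equation}

By scaling we may assume $t=-1$, so that $\tau=1-|t_0|$. For $h=f-\phi$ we have $Hess(h)=\frac12(1-\tau^{-1})g-E$, and so $\|dd^ch\|_2\le C\varepsilon$. By Theorem \ref{thm-gauge} at $3\tau$, (\ref{boch}) and (\ref{hyp}), there is a bounded function $v_0$ with bounded gradient such that $\|d^cf-dv_0\|_4\le C$. Lemma \ref{lem-ell} bounds $\|\nabla\phi\|_4$, so $\|d^ch-dv_0\|_4\le C$ as well. The projection $\gamma=d^ch-dv$ therefore has $\|\gamma\|_2\le C$ and, by the same lemma, $\|\gamma\|_1\le C\varepsilon$. Consequently
\[
\|\gamma\|_2^2=\int\langle\gamma,d^ch-dv_0\rangle\,d\nu\le C\|\gamma\|_{4/3}\le C\sqrt\varepsilon .
\]

The function $G=e^{(h+iv)/2}$ satisfies $|G|^2e^{-f}=e^{-\phi}$ and $|\bar\partial G|\le|\gamma||G|$. By (\ref{hor}) there is a holomorphic $F$ with $\|F-G\|\le C\varepsilon^{1/4}$. The last two bounds in (\ref{peak}) follow from this and (\ref{mv}).

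For the first bound, let $\nu'=\nu_{x,-1;-1-\delta}$ with $0<\delta\le1$. By Lemma \ref{lem-geo}, we have $\nu'\le C\delta^{-m}dV$, at least half of the mass of $\nu'$ lies in $B(x,C)$, and $e^{-\phi}\ge c$ on this ball. Thus
\[
\int|F|e^{-f/2}d\nu'\ge c-C\delta^{-m/2}\varepsilon^{1/4}.
\]
Apply Lemma \ref{lem-cont}, choosing first $\delta$ and then $\varepsilon$ small. This proves the claim, and $\varepsilon$ is now fixed.

We next pass from good times to the time $-1$. Take $(x,-1)$ as the pole. For $q$ a power of $2$, consider the times $t$ with
\[
\lambda=\frac1{|t|}\in I_q=\Big[\frac1{3q},\frac2{3q}\Big].
\]
By (\ref{ints}), the mean value of $t^2\|Ric\|_2^2$ over $\lambda\in I_q$ is at most $3m$. The mean values of $t^2\|E\|_2^2$ over the intervals $I_q$ have sum at most $3|\mu|$. So we can choose $\varepsilon^{-1}\le q\le C$ for which the latter mean value is at most $\varepsilon^2/5$. Good times then account for more than half of $I_q$. Since $I_q$ is symmetric about $1/2q$, two good times satisfy $\lambda_1+\lambda_2=1/q$.

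Let $F',F''$ be the corresponding functions from (\ref{peak}), and put $F=(F'F'')^q$. Then
\[
|F|^2e^{-f}=\big(|F'|^2e^{-\lambda_1f}\big)^q\big(|F''|^2e^{-\lambda_2f}\big)^q .
\]
By Lemma \ref{lem-geo}(i) and (\ref{peak}), $|F|^2e^{-f}(x)\ge c$ and $\|F\|\le C$. This proves the Theorem.
\end{proof}

Holomorphic functions on $M$ descend to $Y$. Hence the smooth semipositive form
\[
\theta=dd^c\log K
\]
is pulled back from $Y$, and $\theta^{k+1}=0$. Let $l=m-k$. Let $S_p$ be the $p$-th elementary symmetric function of the eigenvalues of $\theta$ with respect to $\omega_t$, and write $J_t=S_k$. Thus
\[
S_1=\Delta\log K,\qquad\theta^k\wedge\omega_t^l=k!\,l!\,J_t\,dV_t .
\]

\begin{prop}\label{prop-sch}
For $t\in[-1,0)$ we have $\theta\le C\omega_t$. Moreover, $\Box\log J\le C$ wherever $J>0$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop-sch}]
For $I=(a_0<\dots<a_p)$ consider the holomorphic $p$-form
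\[
\xi_I=\sum_j(-1)^jF_{a_j}\,dF_{a_0}\wedge\dots\wedge\widehat{dF_{a_j}}\wedge\dots\wedge dF_{a_p}.
\]
Then $K^{p+1}S_p$ is a constant multiple of $\sum_I|\xi_I|^2$. To check this at a point, change the basis unitarily so that only $F_0$ is nonzero there, and use the Cauchy-Binet formula.

For a holomorphic form, the curvature term in the Bochner formula involves only $Ric$. It cancels the time derivative of the metric, so $\Box|\xi_I|^2=-2|\nabla\xi_I|^2$. Since $\nabla^{0,1}\xi_I=0$, the Cauchy-Schwarz inequality gives $\Box\log\sum|\xi_I|^2\le0$. Therefore
\begin{equation}\label{plu}
\Box\log S_p\le(p+1)S_1 .
\end{equation}

By Theorem \ref{thm-berg} and Lemma \ref{lem-geo}(i), $\log K-u$ is bounded on $M\times[-2,0)$. It satisfies $\Box(\log K-u)=m-S_1$. At a maximum point of
\[
\log\big((t+2)\chi^2S_1\big)+3(\log K-u)
\]
on $M\times(-2,t_1]$, where $t_1<0$, we get from (\ref{plu})
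\[
0\le-S_1+3m+(t+2)^{-1}+C\chi^{-2}.
\]
Hence $(t+2)\chi^2S_1\le C$ at that point, and so everywhere. This bounds $S_1$ for $t\ge-1$. The second claim now follows from (\ref{plu}).
\end{proof}

Let $Y^\circ$ be a dense Zariski open subset of the smooth locus of $Y$ over which $\pi$ is a submersion. By (\ref{id}), $[\omega_t]=4\pi|t|c_1(M)$. So for $y\in Y^\circ$,
\begin{equation}\label{fib}
b(t):=\int_{\pi^{-1}(y)}\omega_t^l=|t|^l\,b(-1),\qquad b(-1)\ge(4\pi)^l .
\end{equation}

Given $x\in M$, choose the basis so that $F_a(x)=0$ for $a\ge1$. Put
\[
z=(F_a/F_0)_{a\ge1},\qquad U_x=\{|z|<1\},
\]
with $|z|=\infty$ where $F_0=0$. Then $1+|z|^2=K/|F_0|^2$, and $U_x$ is a union of fibers. On $\{|z|\le2\}$ the form $\theta=dd^c\log(1+|z|^2)$ is comparable to $dd^c|z|^2$.

\begin{prop}\label{prop-U}
We have $B(x,c)\subset U_x\subset\{|z|\le2\}\subset B(x,C)$. In particular, the fibers of $\pi$ have diameter at most $C$ in $(M,g)$. For $t\in[-1,0)$,
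\begin{equation}\label{lel}
\int_{U_x}J_t\,dV_t\ge c|t|^l .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop-U}]
The first inclusion holds because $z(x)=0$ and $|\nabla z|\le C$ on $U_x$, by Proposition \ref{prop-sch}.

For the last inclusion, let $D\ge2$. Take $0\le\zeta\le1$ vanishing on $B(x,1)$ and equal to $1$ outside $B(x,D)$, with $|\nabla\zeta|\le2/D$. By (\ref{hor}) there is a holomorphic $F$ with $\|F-\zeta F_0\|\le C/D$. By (\ref{mv}) and Theorem \ref{thm-berg},
\[
|\langle F,F_0\rangle|=|F(x)|\,K(x)^{-1/2}\le C/D .
\]
Hence $\int\zeta|F_0|^2e^{-f}\le C/D$. Using (\ref{mv}) again, we get $|F_0|^2/K\le C/D$ outside $B(x,D+1)$. A large $D$ gives the inclusion.

Let $z'$ consist of finitely many components of $z$, enough that $|z'|>1/2$ on $\partial U_x$. Then $z'$ maps $U_x\cap\{|z'|<1/2\}$ properly to the Euclidean ball of radius $1/2$. It descends to a proper map on an open subset of $Y$, and this map is finite because $Y$ is affine. Its image is thus an analytic set of pure dimension $k$ through the origin. By Lelong's inequality the volume of the image is at least $c(k)>0$. Since $\theta\ge c\,dd^c|z'|^2$ on $U_x$, we conclude that $\int_{\pi(U_x)}\theta^k\ge c$. Integrating along the fibers and using (\ref{fib}), we obtain (\ref{lel}).
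\end{proof}

\section{Volume of shrinking solitons and the Poincar\'e inequality}\label{sec-vol}

We first estimate how a ball of $g=g_{-1}$ loses volume under the flow. The argument is that of the Chern-Levine-Nirenberg inequality.

\begin{prop}\label{prop-vol}
For $t\in[-1,0)$ and $A\ge1$ we have $\Vol_t(B(x,A))\le C_A|t|^l$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop-vol}]
Recall that $2\rho_t=2\rho-dd^c\log(dV_t/dV)$. Using (\ref{id}) at the times $t$ and $-1$, we find
\begin{gather*}
\omega_t=|t|\omega+(1-|t|)\theta+dd^c\varphi,\\
\varphi=(u_t-f)+(1-|t|)(f-\log K)-|t|\log(dV_t/dV).
\end{gather*}
By Lemma \ref{lem-geo}(i) and Theorem \ref{thm-berg}, $|\varphi|\le C$.

Choose cut-off functions $\zeta_0,\dots,\zeta_m$ of $|z|^2$, supported in $\{|z|\le2\}$, with $\zeta_0=1$ on $U_x$ and $\zeta_{i+1}=1$ on the support of $\zeta_i$. Then $\pm dd^c\zeta_i\le C\zeta_{i+1}\theta$. Let $T$ be a product of $m-1$ factors chosen from $\omega_t,\omega,\theta$. Integrating by parts twice gives
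\[
\int\zeta_i\,\omega_t\wedge T\le\int\zeta_{i+1}(|t|\omega+C\theta)\wedge T .
\]
Apply this $m$ times. Since $\theta^{k+1}=0$ and $\theta\le C\omega$, we get
\[
\int_{U_x}\omega_t^m\le\int\zeta_m(|t|\omega+C\theta)^m\le C|t|^l\Vol B(x,C)\le C|t|^l .
\]
By Lemma \ref{lem-geo}(ii) and Proposition \ref{prop-U}, the ball $B(x,A)$ is covered by at most $C_A$ sets $U_y$.
\end{proof}

The next lemma compares gradients at two different times.

\begin{lem}\label{lem-avg}
Let $s,t\in[-1,0)$ and $h\in C^\infty(M)$. Define
\[
\bar h(y)=\frac1{b(t)}\int_{\pi^{-1}(y)}h\,\omega_t^l,\qquad y\in Y^\circ,
\]
and regard $\bar h$ as a function on $\pi^{-1}(Y^\circ)$. If $\Omega$ is an open union of fibers, then
\[
\int_\Omega J_s\,|\nabla\bar h|_{g_s}\,dV_s\le C|t|^{-l}\int_\Omega|\nabla h|_{g_t}\,dV_t .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-avg}]
We may restrict to the part of $Y^\circ$ where $\theta>0$, since $J_s=0$ over the rest. Let $X$ be a tangent vector there, and let $\tilde X$ be its horizontal lift with respect to $g_t$. The form $\omega_t$ is closed, and $\iota_{\tilde X}\omega_t$ vanishes on the fiber. By Cartan's formula,
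\[
d\bar h(X)=\frac1{b(t)}\int_{\pi^{-1}(y)}dh(\tilde X)\,\omega_t^l .
\]
Let $\lambda$ be the least of the $k$ positive eigenvalues of $\theta$ with respect to $\omega_t$. Then $|\tilde X|_{g_t}\le\lambda^{-1/2}|X|_\theta$, and $\lambda^{-1/2}J_t\le C$ by Proposition \ref{prop-sch}. Hence
\[
\int_{\pi(\Omega)}|d\bar h|_\theta\,\theta^k\le\frac1{b(t)}\int_\Omega|\nabla h|_{g_t}\lambda^{-1/2}\,\theta^k\wedge\omega_t^l\le\frac C{b(t)}\int_\Omega|\nabla h|_{g_t}\,dV_t .
\]
On the other hand, $|\nabla\bar h|_{g_s}\le C|d\bar h|_\theta$. So the left side in the Lemma is at most $Cb(s)\int_{\pi(\Omega)}|d\bar h|_\theta\,\theta^k$. We conclude by (\ref{fib}).
\end{proof}

From now on $h$ is a fixed smooth function, and $\bar h$ is its fiber average with respect to $\omega$. For $r>0$ put
\begin{gather*}
s_r=-\max\{r,1\}^2,\qquad Q(x,r,A)=B_{s_r}(x,Ar),\\
I(x,r,A)=\frac r{V(r)}\int_{Q(x,r,A)}|\nabla h|\,dV .
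\end{gather*}
The gradient and the volume in the last formula are those of $g$. For $r\ge1$, rescale the flow by $r^{-2}$, so that $s_r$ becomes $-1$ and $g$ becomes the metric at time $-r^{-2}$. Then Proposition \ref{prop-vol} and (\ref{lel}) give
\begin{equation}\label{volQ}
\Vol Q(x,r,A)\le C_AV(r),\qquad\Vol Q(x,r,C)\ge cV(r).
\end{equation}
For $r\le1$ the same bounds hold by Lemma \ref{lem-geo}(ii).

\begin{lem}\label{lem-conc}
Let $r\le1$ and $w=h$, or let $r\ge1$ and $w=\bar h$. Given $A\ge1$ and $\varepsilon>0$, there is $C'=C_{A,\varepsilon}$ with the following property. For each $x$ there is $a\in\mathbb R$ such that
\[
\Vol_{s_r}\big\{y\in Q(x,r,A):|w(y)-a|>C'I(x,r,C')\big\}\le\varepsilon r^{2m}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-conc}]
Rescale the flow by $r^{-2}$. For each small $\kappa>0$ we will find two objects. The first is a heat kernel measure $\nu$, with $1/4\le\tau\le1/2$, which dominates $c_A\,dV_{s_r}$ on $Q(x,r,A)$. The second is a compactly supported Lipschitz function $0\le\zeta\le1$ with
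\begin{equation}\label{zeta}
\int(1-\zeta+|\nabla\zeta|)\,d\nu\le C\kappa,\qquad\int\zeta|\nabla w|\,d\nu\le C_\kappa I,
\end{equation}
where $I=I(x,r,C_\kappa)$.

This suffices. Indeed, let $a$ be a median of $w$ for $\nu$. For $\lambda>0$ put
\[
q=\zeta\min\{1,(w-a)_+/\lambda\}.
\]
This function is bounded, has integrable gradient, and is locally Lipschitz outside a proper analytic subset. Hence $q\in W^{1,1}$. It vanishes on a set of measure at least $1/2$. So (\ref{var}) and (\ref{zeta}) give
\[
\int q^2d\nu\le2\Var(q)\le C\kappa+C_\kappa I/\lambda .
\]
Therefore
\[
\nu\{w>a+\lambda\}\le4\int q^2d\nu+\nu\{\zeta<\tfrac12\}\le C\kappa+C_\kappa I/\lambda .
\]
The same holds for $\{w<a-\lambda\}$. Choosing $\kappa$ small and then $\lambda$ a large multiple of $I$ gives the conclusion. If $I=0$, let $\lambda\to0$.

If $r\le1$, let $\nu$ live on the time slice of $g$, with pole at $x$ and $\tau=1/2$. Let $\zeta$ cut off between the balls of radii $\kappa^{-1}$ and $\kappa^{-1}+1$ about $x$. The required properties follow from Lemma \ref{lem-geo}.

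Now let $r\ge1$, so that $s_r$ has become $-1$. By (\ref{lel}), there is $x'\in U_x$ with $J(x',-1/2)\ge c$. Take $(x',-1/2)$ as the pole. Let $C_1$ be an upper bound for $J+1$ on $M\times[-1,0)$, and put
\[
\delta=\tfrac12\exp(-e^{1/\kappa}),\qquad L=\log\frac{C_1}{J+\delta}\ge0,\qquad G=\log(1+L).
\]
The function $\log(J+\delta)$ is a convex function of $\log J$ with slope in $[0,1]$. By Proposition \ref{prop-sch} and continuity, $\Box L\ge-C$. Hence
\[
\Box G\ge|\nabla G|^2-C .
\]
Moreover $G(x',-1/2)\le C$, independently of $\delta$. By Lemma \ref{lem-duh}, there is a time $s\in[-1,-3/4]$ such that $\nu=\nu_{x',-1/2;s}$ satisfies
\[
\int(G+|\nabla G|^2)\,d\nu\le C .
\]

Let $\zeta$ be the product of $(1-\kappa G)_+$ and a cut-off between $B_s(x',\kappa^{-1})$ and $B_s(x',\kappa^{-1}+1)$. The first bound in (\ref{zeta}) follows. Where $\zeta>0$ we have $L<e^{1/\kappa}$, and so $J_s\ge\delta$. By Lemma \ref{lem-geo}(iii) and Proposition \ref{prop-U}, the support of $\zeta$ lies in an open union of fibers contained in $B_{-1}(x,C_\kappa)$. Since $\nu\le C\,dV_s$, Lemma \ref{lem-avg} with $t=-r^{-2}$ gives the second bound in (\ref{zeta}). Here the factor $|t|^{-l}=r^{2l}$ combines with the scaling factor $r^{1-2m}$ to give $r/V(r)$. Finally, $\nu\ge c_A\,dV_{-1}$ on $B_{-1}(x,A)$ by Lemma \ref{lem-geo}.
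\end{proof}

We can now prove the main theorem by a telescoping argument, as in \cite{HK}.

\begin{proof}[Proof of Theorem \ref{thm-main}]
We use radii $r=2^i$ with $i\in\mathbb Z$. For $r\le1$, let $a_r(x)$ be a median of $h$ on $B(x,r)$. For $r\ge1$, let $\bar a_r(x)$ be a median of $\bar h$ on $Q(x,r,1)$ with respect to $dV_{s_r}$.

Let $y\in Q(x,r,A)$ and $r'\in\{r,r/2\}$. By Lemma \ref{lem-geo}, the set $Q(y,r',1)$ lies in $Q(x,r,A+C)$ and has $g_{s_r}$-volume at least $cr^{2m}$. Also $dV_{s_{r'}}$ and $dV_{s_r}$ are comparable. Lemma \ref{lem-conc}, with $\varepsilon$ small, therefore gives
\begin{equation}\label{med}
\begin{aligned}
|a_{r'}(y)-a_r(x)|&\le C_AI(x,r,C_A)&&\text{if }r\le1,\\
|\bar a_{r'}(y)-\bar a_r(x)|&\le C_AI(x,r,C_A)&&\text{if }r'\ge1 .
\end{aligned}
\end{equation}
Since $a_r(y)\to h(y)$ as $r\to0$, we obtain for $r\le1$ and $y\in Q(x,r,A)$ that
\begin{equation}\label{tel}
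|h(y)-a_r(x)|\le C_AI(x,r,C_A)+C\sum_{j\ge0}I(y,2^{-j}r,C).
\end{equation}

We next connect the two kinds of medians. Integrate (\ref{tel}), with $r=1$, over $U_x\subset B(x,C)$. By Fubini's theorem and Lemma \ref{lem-geo}(ii),
\[
\int_{U_x}|h-a_1(x)|\,dV\le CI(x,1,C).
\]
The function $\bar h$ is the conditional expectation of $h$ on the fibers for the measure $J\,dV$. Since $J\le C$,
\[
\int_{U_x}|\bar h-a_1(x)|\,J\,dV\le\int_{U_x}|h-a_1(x)|\,J\,dV\le CI(x,1,C).
\]
By (\ref{lel}) and Chebyshev's inequality, $|\bar h-a_1(x)|\le CI(x,1,C)$ on a subset of $U_x$ of volume at least $c$. Lemma \ref{lem-conc} for $\bar h$ now gives
\[
|\bar a_1(x)-a_1(x)|\le CI(x,1,C).
\]
Together with (\ref{med}), this shows that (\ref{tel}) holds for $r>1$ as well, with $\bar a_r(x)$ in place of $a_r(x)$.

Apply this to a smooth function $h$ with $|\nabla h|\le2$ which approximates $d(x,\cdot)$ uniformly. By (\ref{volQ}), $I(y,r,A)\le C_Ar$ for all $y$ and $r$. So (\ref{tel}) gives $d(x,y)\le C_Ar$ for $y\in Q(x,r,A)$. Combining this with Lemma \ref{lem-geo}(iii), we have
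\[
B(x,r)\subset Q(x,r,C),\qquad Q(x,r,A)\subset B(x,C_Ar).
\]
The volume estimate in the Theorem now follows from (\ref{volQ}).

For general $h$ and $y\in B(x,r)$, inequality (\ref{tel}) becomes
\[
|h(y)-a|\le C\sum_{j\ge0}\frac{2^{-j}r}{V(2^{-j}r)}\int_{B(y,C2^{-j}r)}|\nabla h|,
\]
where $a$ does not depend on $y$. By the volume estimate, averaging over balls of a fixed radius is bounded on $L^p$, uniformly in the radius. Hence
\[
\|h-a\|_{L^p(B(x,r))}\le Cr\,\|\nabla h\|_{L^p(B(x,Cr))}.
\]
We may replace $a$ by $h_B$, and pass to arbitrary $r$, at the cost of a constant. Under volume doubling, Jerison's covering argument \cite[Section 5.3]{SC} replaces $B(x,Cr)$ by $B(x,r)$. This proves the Theorem.
\end{proof}

\section{Harmonic functions on shrinking K\"ahler-Ricci solitons}\label{sec-har}

We recall the theorem of Grigor'yan \cite{G} and Saloff-Coste \cite[Chapter 5]{SC}. On a complete manifold, volume doubling and the $L^2$ Poincar\'e inequality on all balls imply the scale invariant parabolic Harnack inequality and two-sided Gaussian bounds for the heat kernel. They also imply the elliptic Harnack inequality and the mean value inequality for nonnegative subharmonic functions. By Theorem \ref{thm-main}, all of these hold on $M$.

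\begin{proof}[Proof of Theorem \ref{thm-har}]
Let $h$ be positive and harmonic. Apply the Harnack inequality to $h-\inf h$ on $B(x,r)$ and let $r\to\infty$. This gives $h=\inf h$.

For the dimension estimate we follow Li \cite{L}. Let $D_r=\{2\sqrt f\le r\}$. For large $r$ we have $|\nabla f|^2\ge r^2/8$ on $\partial D_r$, by Corollary \ref{cor-R}. The co-area formula and $\Delta f\le m$ then give
\begin{equation}\label{coarea}
\frac d{dr}\Vol(D_r)\le\frac Cr\int_{\partial D_r}|\nabla f|=\frac Cr\int_{D_r}\Delta f\le Cr^{2k-1}.
\end{equation}

Take a subspace of $\mathcal H_\alpha$ of finite dimension $N$, and put $\varepsilon=1/\alpha$. The Gram determinant of a fixed basis in $L^2(D_r)$ is positive for large $r$, and is $O(r^{N(2\alpha+2k)})$. So there are arbitrarily large $r$ for which it grows by a factor at most $(1+\varepsilon)^{N(2\alpha+2k+1)}$ between $r$ and $(1+\varepsilon)r$. For such $r$, let $h_1,\dots,h_N$ be a basis which is orthonormal in $L^2(D_{(1+\varepsilon)r})$. By the inequality of the arithmetic and geometric means,
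\[
\int_{D_r}\sum h_i^2\ge N(1+\varepsilon)^{-(2\alpha+2k+1)}\ge cN .
\]

On the other hand, $2\sqrt f$ is $1$-Lipschitz. So for $y\in D_r$, the ball about $y$ of radius $(1+\varepsilon)r-2\sqrt{f(y)}$ lies in $D_{(1+\varepsilon)r}$. Rotate the basis so that only one $h_i$ is nonzero at $y$. If $\varepsilon r\ge1$, the mean value inequality and Theorem \ref{thm-main} give
\[
\sum h_i^2(y)\le C\big((1+\varepsilon)r-2\sqrt{f(y)}\big)^{-2k}.
\]
We integrate over $D_r$ using (\ref{coarea}), and let $r\to\infty$. The result is $cN\le C\varepsilon^{1-2k}=C\alpha^{2k-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-heat}]
The heat kernel bounds were recalled above. They show that $\int_1^\infty H_0\,dt$ is finite exactly when $k\ge2$, which is the statement about parabolicity.

Given $\Omega$, choose $r$ with $V(r)=C\Vol(\Omega)$, where $C$ is so large that every ball of radius $r$ has volume at least $2\Vol(\Omega)$. On each such ball $B$, the $L^1$ Poincar\'e inequality gives
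\[
\Vol(\Omega\cap B)\le Cr\,Area(\partial\Omega\cap B).
\]
Summing over a covering with bounded overlap, we get $\Vol(\Omega)\le Cr\,Area(\partial\Omega)$. This is the stated inequality.
\end{proof}

\begin{remark}
In \cite{MS} a shrinking soliton was shown to be nonparabolic when $\sup R<m-1$. In the K\"ahler case, Corollary \ref{cor-heat} replaces this condition by an exact criterion which involves only the complex structure. When $k\ge2$, it also shows that the minimal positive Green's function is comparable to $d(x,y)^{2-2k}$ for $d(x,y)\ge1$.
\end{remark}

\end{document}
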